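# The cohomology of the moduli space of curves beyond the stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $H^k(\mathcal M_g;\mathbb Q)$ for all $k\le \frac45g-1$: it is generated by the κ classes, subject to exactly the Faber–Zagier relations. The Madsen–Weiss theorem covers only $k\le\frac23(g-1)$. The main step is the rational computation of the secondary stable homology of mapping class groups, a problem posed by Galatius, Kupers and Randal-Williams.

## 1. Introduction

Arbarello and Cornalba [AC] proved that $H^k(\overline{\mathcal M}_{g,n};\mathbb Q)$ vanishes for $k=1,3,5$, and gave generators and relations for $H^2$. The general question is in which degrees the cohomology of moduli spaces of curves is tautological, and what the relations are. Their induction has since been pushed further [BFP, CLP]; see the survey [Pa]. Progress is limited by our knowledge of the open moduli spaces, which in large genus essentially stops at the stable range.

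To state the relations, put
$$A(t)=\sum_{i\ge0}\frac{(6i)!}{(3i)!\,(2i)!}t^i,\qquad B(t)=\sum_{i\ge0}\frac{6i+1}{6i-1}\,\frac{(6i)!}{(3i)!\,(2i)!}t^i,$$
$$C_{3i}=t^iA,\qquad C_{3i+1}=t^iB,\qquad \Psi=A+\sum_{j\ge1}p_jC_j .$$
The index of a series $C_j$, or of a variable $p_j$ or $q_j$, is never congruent to $2$ modulo $3$. Let $\gamma$ be obtained from $\log\Psi$ by replacing $t^i$ with $\kappa_it^i$. On $\mathcal M_{g,N}$, with the κ classes of [AC] and $\kappa_0=2g-2+N$,
$$\Big[e^{-\gamma}\prod_{a}C_{j_a}(t\psi_a)\Big]_{t^rp^\mu}=0\quad\text{whenever}\quad 3r-g-1-|\mu|-\sum_a j_a\in2\mathbb Z_{\ge0}.\tag{1}$$
Here $\mu$ is a partition and $a$ runs over the marked points. For $N=0$ these are the *Faber–Zagier relations*, proved in the Chow ring in [PP]. For general $N$ they are the restrictions of Pixton's relations [Pi1], proved in cohomology in [PPZ].

**Previously known results.**

* The map $\mathbb Q[\kappa_1,\kappa_2,\dots]\to H^*(\mathcal M_g;\mathbb Q)$ is an isomorphism in degrees at most $(2g-2)/3$, by Harer [H], Boldsen [Bo] and Madsen–Weiss [MW]. Relations begin in codimension $\lfloor g/3\rfloor+1$.
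* The Faber–Zagier relations are conjectured to span all relations among the κ classes [PP]. This is known for $g\le23$ (Faber) and $g=25$ (Pixton), and is open in every other genus; see [Pi2]. To our knowledge, it was not known in any range of codimensions $r\le cg$ with $c>1/3$. Its analogue for $\overline{\mathcal M}_{g,n}$ has recently been disproved [O].
* Galatius, Kupers and Randal-Williams [GKR] proved that the failure of rational homological stability is periodic in degrees up to about $4g/5$. They obtained partial information on the first few periodic groups and asked for a computation of all of them.

**New results.** Let $\mathsf p(r)$ be the number of partitions of $r$. Let $\mathsf a(m)$ be the number of partitions of $m$ with no part in $\{5,8,11,\dots\}$, with $\mathsf a(m)=0$ for $m<0$.

**Theorem A.** *Let $g\ge2$.*

1. *For $k\le\frac45g-1$, the group $H^k(\mathcal M_g;\mathbb Q)$ is spanned by monomials in the κ classes. In particular it vanishes for odd $k$.*
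2. *For $r\le\frac25g$, the Faber–Zagier relations of codimension $r$ form a basis of the relations among the κ classes, both in cohomology and in the Chow ring. Hence the tautological ring satisfies*
$$\dim R^r(\mathcal M_g)=\mathsf p(r)-\mathsf a(3r-g-1).$$

This dimension formula was predicted by Faber and Zagier (see [F]). It follows that $R^r(\mathcal M_g)\to H^{2r}(\mathcal M_g;\mathbb Q)$ is an isomorphism for $2r\le\frac45g-1$. Also, every class on $\overline{\mathcal M}_g$ of degree at most $\frac45g-1$ is a κ polynomial plus a class supported on the boundary.

Let $\Gamma_{g,n}$ be the mapping class group of a genus $g$ surface with one boundary circle and $n$ marked points. Let $\lambda\in H_2(\Gamma_{3,0};\mathbb Q)$ be the class with $\kappa_1(\lambda)=1$. Define
$$\sum_D b_n(D)x^D=\Big(\frac{1+x}{1-x^3}\Big)^n\prod_{j\ge1,\ j\not\equiv2\,(3)}\frac1{1-x^j},$$
and put $b_n(D)=0$ unless $D$ is a non-negative integer.

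**Theorem B.** *For all integers $g,d$ and all $n\ge0$, the secondary stable homology group*
$$\operatorname*{colim}_{k}\,H_{d+2k}(\Gamma_{g+3k,n},\Gamma_{g+3k-1,n};\mathbb Q),$$
*formed by multiplication by $\lambda$, has dimension $b_n(\frac32d-g)$. In particular it vanishes for odd $d$.*

Theorem A follows from the proof of Theorem B and the periodicity theorem of [GKR], which is the source of the slope $4/5$. We do not prove the Faber–Zagier conjecture in all codimensions.

**Method.** Take homology with coefficients in the exterior algebra of the first homology of the surface. The Lefschetz $SL_2$ exchanges ordinary stabilization $\sigma$ with a second stabilization $\sigma'$. So the result of inverting $\sigma'$ is computed by known stable cohomology. A gluing construction converts $\sigma'$ into $\lambda$, at the price of introducing nodes, and weights let us return to smooth curves. This gives an upper bound for the secondary stable homology. The relations (1) give a matching lower bound.

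The $SL_2$ action was used to produce tautological relations by Polishchuk [Po] and Yin [Y], and twisted classes were used for that purpose by Morita [Mo]. Here we use them to show that there are no further relations and no further classes. We were also guided by Janda's view of (1) as a regularity condition along a discriminant [J].

## 2. Set-up and quoted results

From now on coefficients are complex.

Let $X_{g,n}\subset\bar X_{g,n}$ be the moduli stacks of smooth, respectively stable, genus $g$ curves with marked points $x_0,\dots,x_n$ and a non-zero tangent vector at $x_0$. Removing a small disc around $x_0$, we view these curves as surfaces with one boundary circle. Then $X_{g,n}\simeq B\Gamma_{g,n}$.

Sewing such surfaces into a disc with holes gives the usual action of the little 2-discs operad. In particular there are products
$$\bar X_{h,m}\times\bar X_{g,n}\to\bar X_{h+g,m+n},$$
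which are coherently associative, and commutative up to homotopy and relabelling. They create no new nodes. On smooth curves they are boundary connected sum.

We usually fix $n$ and omit it. The stabilization map $\bar X_{g-1}\to\bar X_g$ is *right* multiplication by a point of $X_{1,0}$. For $Z=X$ or $\bar X$, put
$$H(Z)=\bigoplus_{g,d}H_d(Z_g),\qquad H(Z/\sigma)=\bigoplus_{g,d}H_d(Z_g,Z_{g-1}).$$
These are *left* modules over the graded-commutative ring $\bigoplus_g H_*(Z_{g,0})$. Let $\sigma\in H_0(X_{1,0})$ be the class of a point. There is a long exact sequence of modules
$$\cdots\to H(Z)\xrightarrow{\sigma}H(Z)\to H(Z/\sigma)\xrightarrow{\partial}H(Z)\to\cdots,$$
so $\sigma^2$ kills $H(Z/\sigma)$. A subscript $\lambda$ means that $\lambda$ is inverted. We write $z\mapsto\bar z$ for maps induced by $X\subset\bar X$.

Besides (1), we quote three results.

**(Q1) Secondary stability** [GKR, Theorem A]. For $n=0$, the map $\lambda:H_d(X_g,X_{g-1})\to H_{d+2}(X_{g+3},X_{g+2})$ is an isomorphism if $5d\le4g-4$.

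**(Q2) Low-degree cohomology** [AC, Theorems 2.1 and 2.2]. We have $H^1(\overline{\mathcal M}_{g,1})=0$. The group $H^2(\overline{\mathcal M}_{g,1})$ is spanned by $\kappa_1,\psi,\delta_{\rm irr},\delta_1,\dots,\delta_{g-1}$, where $\delta_i$ is the class of curves with an unmarked tail of genus $i$. These classes are independent for $g=3$. For $g=2$ the only relation is $5\kappa_1=5\psi+\delta_{\rm irr}+7\delta_1$.

For the third result, let $V$ be the local system on $X_g$ given by the first homology of the surface. We identify it with its dual by the intersection form. Let $\pi:\mathcal C\to X_g$ be the universal surface with boundary, and $e$ its vertical Euler class. Let $L\in H^1(\mathcal C,\partial\mathcal C;V)$ be the class that restricts to Poincaré duality on each fibre. Define
$$\kappa_{ij}=\pi_!(e^iL^j)\in H^{2i+j-2}(X_g;\Lambda^jV)\quad(i+j\ge2),\qquad \xi_a=x_a^*L\in H^1(X_g;V).$$
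Let $\mathcal T$ be the polynomial ring on the $\kappa_{ij}$ and on $\psi_a,\xi_a$ for $1\le a\le n$. It is bigraded by cohomological degree $d$ and exterior degree $j$.

**(Q3) Stable cohomology.** For fixed $d,j,n$ and large $G$, the map $\mathcal T^{d,j}\to H^d(X_{G,n};\Lambda^jV)$ is an isomorphism.

This is the Cohen–Madsen theorem [CM] for surfaces mapping to $\mathbb{CP}^\infty$; see also [ER]. Indeed, $H^*(X_{G,n};\Lambda V)$ is the cohomology of the space of surfaces with a degree zero line bundle trivialized on the boundary. That space fibres over $(BSO(2)\times\mathbb{CP}^\infty)^n$ by restriction to the marked points. The fibre is the corresponding space of surfaces with $n+1$ boundary circles, whose stable cohomology is $\mathbb C[\kappa_{ij}]$. Now apply Leray–Hirsch.

In particular, $H^*(X_{\infty,n})$ is the ring $S=\mathbb C[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]$.

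## 3. Weights

Call the component of a stable curve that contains $x_0$ its *root*. If the normalized root has genus $g'$ and $n'$ special points besides $x_0$, put $c=3(g-g')+(n-n')$. Smoothing a node on the root lowers $c$. Smoothing any other node leaves $c$ unchanged.

Hence the loci $U_i=\{c\le i\}\subset\bar X$ are open, and $U_0=X$. Each component of $U_i\smallsetminus U_{i-1}$ is a smooth substack $[(X_{g',n'}\times Y)/K]$, where $Y$ is a product of moduli spaces of stable curves and $K$ is finite. Multiplying by a smooth unmarked surface changes only $g$ and $g'$. The Thom isomorphism therefore gives an isomorphism of $\mathbb C[\sigma]$-modules
$$H(U_i,U_{i-1})_\lambda\cong\bigoplus\big(H(X_{\bullet,n'})_\lambda\otimes H_*(Y)\big)_K .\tag{2}$$
On each summand it shifts degree and weight by the same amount.

Let $U'\subset U$ be two of the spaces $\emptyset,U_i,\bar X$. The group $H^d(U,U')$ has weights at least $d$. Deligne's functorial splitting of the weight filtration gives
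$$H(U,U')=\bigoplus_{\delta\ge0}H(U,U')^\delta,$$
where the summand $\delta$ in degree $d$ is dual to weight $d+\delta$. Maps induced by inclusions preserve $\delta$, and connecting maps raise it by one.

Multiplication by $\sigma$ and by $\lambda$ also preserves $\delta$. To see this, consider the boundary stratum where a three-pointed sphere carrying $x_0$ is attached to a smooth curve and to a stable curve. Up to homotopy, the product map is the inclusion of its punctured tubular neighbourhood, in which the two attaching nodes are smoothed. The induced map on cohomology is a specialization map, hence a morphism of mixed Hodge structures [S]; compare [Pik]. Finally, $\sigma$ and $\lambda$ have $\delta=0$.

Since $\delta\ge0$, the sequence
$$0\to H(X)^0\to H(\bar X)^0\to H(\bar X,X)^0\tag{3}$$
is exact. Since $\bar X_g$ is a $\mathbb C^*$-bundle over a smooth proper stack, $H(\bar X)^\delta=0$ for $\delta\ge2$. Since $S$ is generated by algebraic classes, every element of $H(X)^\delta$ with $\delta>0$ is killed by a power of $\sigma$.

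**Lemma 1.**

(a) *If $\sigma$ is injective on $H(X)^0_\lambda$ for all $n$, then it is injective on $H(\bar X,X)^0_\lambda$ for all $n$.*

(b) *If $H(X)^\delta_\lambda=0$ for all $n$, then $H(\bar X,X)^\delta_\lambda=0$ for all $n$.*

*Proof.* Since $Y$ is smooth and proper, (2) transfers each hypothesis to $H(U_i,U_{i-1})_\lambda$. Now use induction on $i$ and the exact sequences
$$H(U_{i-1},X)^\delta\to H(U_i,X)^\delta\to H(U_i,U_{i-1})^\delta .$$
For $\delta=0$ the first arrow is injective. ∎

## 4. A second stabilization

Let $\omega\in\Lambda^2V$ be the symplectic element. The operator $E=\omega\wedge-$ and the dual contraction $F$ generate the Lefschetz action of $SL_2$ on $\Lambda V$. This action commutes with the symplectic group and is compatible with $\Lambda(V_1\oplus V_2)=\Lambda V_1\otimes\Lambda V_2$.

The Weyl element $w=e^Ee^{-F}e^E$ maps $\Lambda^jV$ isomorphically to $\Lambda^{2g-j}V$. Up to sign, conjugation by $w$ exchanges exterior multiplication $\varepsilon(v)$ with contraction $\iota(v)$, for $v\in V$.

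Define $H(X;\Lambda V)$ and $H(X/\sigma;\Lambda V)$ as before, each $X_g$ carrying its own coefficient system. Put
$$\sigma'=\omega\in H_0(X_{1,0};\Lambda^2V).$$
Then $E\sigma=w\sigma=\sigma'$ and $F\sigma=0$. The operators $E,F$ are derivations for the product, and $w$ is multiplicative.

**Lemma 2.** *An element of $H(X;\Lambda V)$ killed by a power of $\sigma$ is killed by a power of $\sigma'$.*

*Proof.* If $\sigma^kx=0$, then $\sigma^kFx=0$ and $\sigma^{k+1}Ex=0$. So the $\sigma$-power torsion is stable under $E$ and $F$, hence under $w^{-1}$. Thus $\sigma^lw^{-1}x=0$ for some $l$. Applying $w$ gives $\sigma'^{\,l}x=0$. ∎

**Proposition 3.** *Let $z$ lie in $H(X/\sigma)$, or in the $\sigma$-power torsion of $H(X)$. If $\sigma'^{\,l}z=0$ for some $l$, then $\bar z$ is killed by a power of $\lambda$.*

*Proof.* For $m=2l$ we construct a map
$$\Theta:H_d(X_{G,n};\Lambda^mV)\to H_{d+m}(\bar X_{G+m,n})$$
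in three steps. Each step commutes with right stabilization at chain level, so $\Theta$ is also defined on the relative groups.

*(i) Adding points.* Let $\mathcal C^m\to X_{G,n}$ be the $m$-th fibre power of the interior of the universal surface. Its fibre has the homotopy type of an $m$-dimensional complex, with top homology $V^{\otimes m}$. Antisymmetrization, followed by the edge map of the Serre spectral sequence, gives
$$H_d(X_{G,n};\Lambda^mV)\to H_d(X_{G,n};V^{\otimes m})\to H_{d+m}(\mathcal C^m).$$

*(ii) Separating points.* Let $\widetilde{\mathcal C}^m\subset\bar X_{G,n+m}$ be the modification of $\mathcal C^m$ in which colliding points bubble off on rational tails. The map $\widetilde{\mathcal C}^m\to\mathcal C^m$ is a proper map between bundles of complex $m$-manifolds. Fibrewise Poincaré duality and pullback of compactly supported cochains give a transfer $H_*(\mathcal C^m)\to H_*(\widetilde{\mathcal C}^m)$. It commutes with base change and with inclusions of open subsets.

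*(iii) Gluing.* Define $\chi:\bar X_{G,n+m}\to\bar X_{G+m,n}$ as follows. Multiply on the left by a fixed disc with $m$ marked points, and glue these to the $m$ added points, creating $m$ nodes. Permuting the added points changes $\chi$ only by a homotopy, because the configuration space of the disc is connected.

Choose simple closed curves $c_1,c_2$ meeting transversally once on a fixed surface in $X_{1,0}$. Let $\beta\in H_2(\bar X_{1,2})$ be the class of the torus $\{x_1\in c_1,\ x_2\in c_2\}$. Put $\lambda'=\chi_*\beta\in H_2(\bar X_{3,0})$.

Step (i) takes $\sigma'^{\,l}z$ to the sum over $S_m$ of the permutations of the product of $z$ with $l$ such tori, one in each new handle. By compatibility with open subsets, step (ii) takes this to the sum of the permutations of $\beta^l\bar z$. Therefore
$$\Theta(\sigma'^{\,l}z)=\pm m!\,\chi_*(\beta^l)\,\bar z=\pm m!\,\lambda'^{\,l}\bar z .$$
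The last equality comes from sliding each pair of fixed points next to its handle. Hence $\lambda'^{\,l}\bar z=0$.

It remains to compare $\lambda'$ with $\lambda$. By (Q2), $H^2(\bar X_{g,0})=H^2(\overline{\mathcal M}_{g,1})/\psi$. So a class in $H_2(\bar X_{3,0})$ is determined by its values on $(\kappa_1,\delta_{\rm irr},\delta_1,\delta_2)$. For $\lambda$ these are $(1,0,0,0)$.

Before gluing, $\lambda'$ is a torus in $\overline{\mathcal M}_{1,5}$ on which the elliptic curve and three of the points are constant. It meets the boundary once, transversally, where $x_1=x_2$. Orient it so that this intersection is positive. Then $\psi_1$ and $\psi_2$ have degree $1$, while the other ψ classes and the Hodge class have degree $0$. Mumford's formula $\kappa_1=12c_1(\mathbb E)-\delta+\sum\psi_a$ gives $\kappa_1=1$.

After gluing, $\kappa_1$ is unchanged, and the pullback formulas of [AC, §1] give $\delta_{\rm irr}=1-2=-1$. No curve in the family has a separating node. So $\lambda'$ has values $(1,-1,0,0)$.

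By (Q2) there is $\eta\in H_2(\bar X_{2,0})$ with $\delta_{\rm irr}=1$, $\delta_1=0$ and $\kappa_1=\frac15$. Then $\sigma\eta$ has values $(\frac15,1,0,0)$. Thus
$$\tfrac65\lambda=\lambda'+\sigma\eta .$$
The two terms on the right commute, and a power of each kills $\bar z$. ∎

## 5. The upper bound

We need the contraction formulas of Kawazumi and Morita [KM]. Regard $\kappa_{ij}$ as an antisymmetric tensor with $j$ indices. Up to non-zero constants, for $j\ge1$:

* contracting one index of $\kappa_{ij}$ with one index of $\kappa_{03}$ gives $\kappa_{i,j+1}$;
* contracting $\xi_a$ with one index of $\kappa_{03}$ gives $\xi_a^2$;
* contracting two indices of $\kappa_{i,j+2}$ with each other gives $\kappa_{i+1,j}$.

All three follow from the fact that the contraction of $L\boxtimes L$ in $H^2(\mathcal C\times_X\mathcal C)$ is plus or minus the diagonal. Both classes vanish when either point lies on a boundary section. Such classes are determined by their restriction to a fibre, where the identity is Poincaré duality.

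Write the surface of genus $G$ as a row of handles. Call a subsurface *standard* if it consists of consecutive handles and contains the marked points. Call a $\Lambda V$-valued group cocycle on $\Gamma_{G,n}$ *local* if, for every standard subsurface $\Sigma'$, its restriction to the mapping class group of $\Sigma'$ takes values in $\Lambda H_1(\Sigma')$.

**Lemma 4.** *For large $G$, the classes $\xi_a$, and the classes $\kappa_{ij}$ with $j\ge1$ other than $\kappa_{02}$, are represented by local cocycles.*

*Proof.* For $\xi_a$ use $\varphi\mapsto\pm[\varphi(c)-c]$, where $c$ is a path from the boundary to $x_a$.

For $\kappa_{03}$, choose free generators of the fundamental group of the unpunctured surface, two in each handle. The Magnus expansion identifies the group ring modulo the cube of the augmentation ideal with $\mathbb C\oplus V\oplus V^{\otimes2}$. The failure of mapping classes to preserve this splitting is a crossed homomorphism to $\operatorname{Hom}(V,V^{\otimes2})=V^{\otimes3}$. Its antisymmetrization $\tau$ is local.

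The class of $\tau$ is non-zero, since it restricts to a non-zero multiple of the Johnson homomorphism on the Torelli group. By (Q3) for $n=0$, it is a combination of $\kappa_{03}$ and $\kappa_{02}\kappa_{11}$. On the subsurface omitting one handle, only the second class has a non-zero component involving that handle. So $\tau$ represents a non-zero multiple of $\kappa_{03}$.

The other $\kappa_{ij}$ are contractions of cup powers of $\kappa_{03}$. These operations preserve locality. ∎

**Proposition 5.** *For large $l$, the map*
$$\sigma'^{\,l}:H_d(X_g,X_{g-1})\to H_d(X_{g+l},X_{g+l-1};\Lambda^{2l}V)$$
*has rank at most $b_n(\frac32d-g)$.*

*Proof.* Put $G=g+l$. Take $l$ so large that Lemma 4 applies, and that (Q3) holds in genera $G-1$ and $G$ in cohomological degrees at most $d$ and exterior degrees at most $2g+1$.

The Weyl element identifies the relative chains with the mapping cone of
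$$C_*(X_{G-1};\Lambda V)\to C_*(X_G;\Lambda V),\qquad x\mapsto x\cdot\sigma' .\tag{4}$$
It carries exterior degree $2l$ in genus $G$ to exterior degree $2g$, which lies in the stable range.

Under restriction to $X_{G-1}$, the class $\kappa_{02}$ acquires a non-zero multiple of the symplectic element of the last handle. All other generators of $\mathcal T$ restrict to themselves. So the transpose of (4) on cohomology is a non-zero multiple of $\partial/\partial\kappa_{02}$, which is surjective. The cohomology of the cone in our range is therefore the subring $\mathcal T'\subset\mathcal T$ generated by all the variables except $\kappa_{02}$.

For $z\in H_d(X_g,X_{g-1})$ we obtain a linear functional
$$\rho(z)=w(\sigma'^{\,l}z)\quad\text{on}\quad\mathcal T'^{\,d,2g}.$$
We show that all these functionals vanish on a large subspace.

For $v_0\wedge\dots\wedge v_k\in\Lambda^{k+1}V$, consider the operator on $\Lambda V$
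$$\sum_s(-1)^s\,\varepsilon(v_0\wedge\dots\widehat{v_s}\dots\wedge v_k)\,\iota(v_s).$$
Let $u$ be one of the local cocycles of Lemma 4. Cap product with $u$, using this action on coefficients, defines a chain map $D_u$. By locality, $D_u$ is defined compatibly on the four standard subsurfaces of genera $g-1,g,G-1,G$. It commutes with right multiplication by $\sigma$ and left multiplication by $\sigma'^{\,l}$. It vanishes on $\Lambda^0V$, so
$$D_u(\sigma'^{\,l}z)=0.$$

Let $D'_u$ be the transpose of $wD_uw^{-1}$. It acts compatibly on the cohomology of $X_G$ and of the cone (4). Hence it preserves $\mathcal T'$, and $\rho(z)$ vanishes on $D'_u\mathcal T'$.

On coefficients, $D'_u$ is given up to sign by
$$\sum_s(-1)^s\,\iota(v_s)\,\varepsilon(v_0\wedge\dots\widehat{v_s}\dots\wedge v_k).$$
Moving $\iota(v_s)$ to the right writes $D'_u$ as a multiplication operator plus a derivation $\partial_u$. This derivation contracts one index of $u$ with one index of its argument. Thus, for $y\in\mathcal T'$,
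$$D'_u(\kappa_{03}^{s+1}y)=(s+1)\,\kappa_{03}^s\,(\partial_u\kappa_{03})\,y+\kappa_{03}^{s+1}D'_uy.\tag{5}$$

By the contraction formulas, we can choose $u$ so that $\partial_u\kappa_{03}$ is a non-zero multiple of any one of
$$\xi_a^2,\qquad\text{or}\qquad\kappa_{ij}\ \text{ with }j\ge2,\ (i,j)\ne(0,2),(0,3).$$
Modulo the images of the $D'_u$, equation (5) rewrites a monomial divisible by one of these classes as a combination of monomials with a higher power of $\kappa_{03}$. That power is at most $d$, so the process terminates. Hence $\rho(z)$ is determined by its values on monomials in
$$\kappa_{03},\qquad\kappa_{i0}\ (i\ge2),\qquad\kappa_{i1}\ (i\ge1),\qquad\psi_a,\qquad\xi_a$$
in which each $\xi_a$ occurs at most once.

Assign to bidegree $(d,j)$ the number $(3d-j)/2$. On the listed variables it equals $0$, $3i-3$, $3i-2$, $3$ and $1$ respectively. On $\mathcal T'^{\,d,2g}$ it equals $\frac32d-g$. The exponent of $\kappa_{03}$ is determined by $d$ and the other exponents. So there are at most $b_n(\frac32d-g)$ such monomials. ∎

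**Corollary 6.** *Let $I$ be the image of $H(X/\sigma)_\lambda\to H(\bar X/\sigma)_\lambda$. Then $\dim I_{g,d}\le b_n(\frac32d-g)$.*

*Proof.* The space $I_{g,d}$ is the increasing union of the images of the groups $H_{d+2k}(X_{g+3k},X_{g+3k-1})$. By Propositions 3 and 5, each image has dimension at most $b_n(\frac32d-g)$. ∎

## 6. The lower bound

Let $\mathcal P_n$ be the space of formal series in the monomials $p^\mu\prod_{a=1}^nq_{a,j_a}$, where $j_a\ge0$. Call $|\mu|+\sum j_a$ the *size* of such a monomial. There are $b_n(D)$ monomials of size $D$.

Define power series $\alpha_i(p)$ by $\sum_{i\ge1}\alpha_it^i=-\log(\Psi(t)/\Psi(0))$. The series $\alpha_1=-60+\cdots$ is a unit. Put
$$\Phi=\exp\Big(\sum_{i\ge1}\alpha_i\kappa_i\Big)\prod_{a=1}^n\Big(\sum_jq_{a,j}C_j(\psi_a)\Big).$$
For $f$ in $S_r^\vee=H_{2r}(X_{\infty,n})$, define
$$\operatorname{ev}(f)=\alpha_1^{-r}\langle f,\Phi\rangle\in\mathcal P_n .$$
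The κ classes are additive under the product of surfaces. Hence $\operatorname{ev}$ is multiplicative, and $\operatorname{ev}(\lambda f)=\operatorname{ev}(f)$.

**Lemma 7.** *If $f$ comes from $H_{2r}(X_{g,n})$, then $\operatorname{ev}(f)$ has no term of size less than $3r-g$.*

*Proof.* On $X_{g,n}$ we have $\psi_0=0$. Apply (1) with $N=n+1$, choosing $j_0\in\{0,1\}$ to satisfy the parity condition. Since $C_{j_0}(0)=\pm1$, every coefficient of $\Psi(0)^{-\kappa_0}\langle f,\Phi\rangle$ of size at most $3r-g-1$ vanishes. The series $\Psi(0)=1-p_1$ is a unit. ∎

We now show that these conditions are independent in a suitable range. Put $u=tA'/A$. The coefficients of $A$ satisfy $iA_i=12(6i-1)(6i-5)A_{i-1}$. This gives
$$B/A=-1+144t+864tu,\qquad u=60t+432t\,(tu'+u+u^2).\tag{6}$$
In particular $u=60t+51840t^2+\cdots$.

**Lemma 8.** *If $P,Q$ are polynomials of degree at most $m$ and $P+Qu=O(t^{2m+2})$, then $P=Q=0$.*

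*Proof.* Suppose $Q\ne0$. Then $v=-P/Q$ is a power series with $Q(v-u)=O(t^{2m+2})$. The expression
$$Q^2\big(v-60t-432t(tv'+v+v^2)\big)$$
is a polynomial of degree at most $2m+1$. Subtracting the same expression for $u$, which is zero, shows that it is $O(t^{2m+2})$. So it vanishes. The differential equation in (6) has a unique power series solution, so $u=v$ is rational. Then $A$ has positive radius of convergence, which is false. ∎

**Proposition 9.** *If $r\ge2D$, then $\operatorname{ev}:S_r^\vee\to\mathcal P_n/(\text{size}>D)$ is surjective.*

*Proof.* The spaces $W_r=\operatorname{ev}(S_r^\vee)$ increase with $r$ and are compatible with products. It suffices to show that every monomial of size $s$ is the *leading part* of an element of $W_{2s}$, meaning its part of least size. By multiplicativity, it is enough to treat $p_j$ for $n=0$ and $q_j$ for $n=1$.

*The variables $p_j$.* The space $W_{2j}$ contains $1$ and $y_i=\alpha_i/\alpha_1^i$ for $i\le2j$. We claim that no non-zero tangent vector at $p=0$ in the directions $p_k$, $k\le j$, kills all these $y_i$.

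Such a vector varies $\Psi$ by $P_0A+Q_0B$, where $P_0(0)=0$, $\deg P_0\le j/3$ and $\deg Q_0\le(j-1)/3$. If it kills the $y_i$, then there is a constant $c$ such that it varies each $\alpha_i$, $i\le 2j$, by $ci\alpha_i(0)$. This says
$$P_0+Q_0B/A+Q_0(0)-cu=O(t^{2j+1}).$$
By (6), the left side is $P+Qu$, where $P,Q$ have degree at most $(j+2)/3$ and $Q=864tQ_0-c$.

For $j\ge3$, Lemma 8 gives $P=Q=0$, so $Q_0=P_0=0$. For $j=1$, we have $P_0=0$ and $Q_0$ is constant. The coefficients of $t$ and $t^2$ give $144Q_0=60c$ and $Q_0=c$, so $Q_0=0$. This proves the claim.

Consequently $W_{2j}$ contains an element
$$p_j+(\text{terms linear in the }p_k,\ k>j)+(\text{terms of degree at least }2).$$
Argue by induction on $j$. Each monomial of degree at least $2$ and size at most $j$ is the leading part of a product of elements already constructed. That product lies in $W_{2j}$ and has no linear terms. Subtracting such products, in order of increasing size, leaves an element with leading part $p_j$.

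*The variables $q_j$.* The series $C_k$ with $k\le j$ are linearly independent modulo $t^{2j+1}$. For $j\ge3$ this follows from (6) and Lemma 8. For $j\le1$ it follows from $A=1+60t+\cdots$ and $B=-1+84t+\cdots$.

Hence a combination of the classes dual to $1,\psi,\dots,\psi^{2j}$ gives an element of $W_{2j}$ whose value at $p=0$ is $q_j$ plus terms $q_k$ with $k>j$. By induction on $j$, its terms $p^\mu q_k$ of size at most $j$ with $\mu\neq\emptyset$ can be removed by subtracting products of elements already constructed. These products lie in $W_{2j}$ and vanish at $p=0$. The result has leading part $q_j$. ∎

## 7. Proof of Theorem B

We treat all $n$ simultaneously. Put $M=H(X)^0_\lambda$.

**Step 1: $\sigma$ is injective on $M$ and on $H(\bar X,X)^0_\lambda$.** Let $z\in H(X)^0$ be killed by $\sigma$. By Lemma 2 and Proposition 3, a power of $\lambda$ kills $\bar z$. By (3), it kills $z$. This proves the first assertion, and Lemma 1(a) gives the second.

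**Step 2: $M/\sigma M\to I$ is an isomorphism, and $\dim I_{g,d}=b_n(\frac32d-g)$.** By (3) and Step 1, $\sigma$ is injective on $H(\bar X)^0_\lambda/M$. Hence $M/\sigma M$ injects into $H(\bar X)_\lambda/\sigma H(\bar X)_\lambda$, which injects into $H(\bar X/\sigma)_\lambda$. So $M/\sigma M\subset I$, and Corollary 6 gives
$$\dim(M/\sigma M)_{g,d}\le\dim I_{g,d}\le b_n(\tfrac32d-g).\tag{7}$$
For odd $d$ all three numbers are zero.

For $d=2r$, we have $M[\sigma^{-1}]_{g,2r}=\operatorname{colim}_kS^\vee_{r+k}$, and $\operatorname{ev}$ is defined on this colimit. By Lemma 7 and Proposition 9, it induces a surjection
$$M[\sigma^{-1}]_{g,2r}\big/M_{g,2r}\longrightarrow\mathcal P_n/(\text{size}\ge3r-g).$$
The target has dimension $\sum_{h>g}b_n(3r-h)$. By Step 1, the source has a filtration with quotients $(M/\sigma M)_{h,2r}$ for $h>g$. Since $g$ is arbitrary, equality holds throughout (7).

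**Step 3: $H(X)^1_\lambda=0$.** Every element of this module is killed by a power of $\sigma$. So it suffices to show that an element $y$ with $\sigma y=0$ vanishes.

Write $y=\partial z$ with $z\in H(X/\sigma)_\lambda$. By Step 2, we may subtract from $z$ a class coming from $M$ and arrange that $\bar z=0$.

After multiplying by a power of $\lambda$, represent $z$ by chains $(x,y)$ on $X$ with $dx=\sigma y$. The vanishing of $\bar z$ provides a chain $b$ on $\bar X$ such that $db=y$ and $x-\sigma b$ is a boundary. Thus $b$ defines a class in $H(\bar X,X)_\lambda$ with $\sigma b=0$ and $\partial b=y$.

The component $b^0$ of this class satisfies the same two equations. By Step 1, $b^0=0$. Hence $y=0$.

**Step 4: $H(X)^\delta_\lambda=0$ for all $\delta\ge1$.** For $\delta\ge2$ we have $H(\bar X)^\delta=0$, so $H(X)^\delta_\lambda$ is a quotient of $H(\bar X,X)^{\delta-1}_\lambda$. This vanishes by Lemma 1(b) and induction on $\delta$.

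Thus $H(X)_\lambda=M$, and $\sigma$ is injective on it. Therefore $H(X/\sigma)_\lambda=M/\sigma M$, whose dimensions were found in Step 2. ∎

## 8. Proof of Theorem A

Now take $n=0$.

**Curves with a tangent vector.** Suppose $5d\le4g$. For every $h>g$ we have $5d\le4h-4$. By (Q1) and Theorem B,
$$\dim H_d(X_h,X_{h-1})=b_0(\tfrac32d-h).$$
So $H_d(X_\infty,X_g)$ vanishes for odd $d$. For $d=2r$ it has dimension at most $\sum_{h>g}b_0(3r-h)$.

When $5r\le2g$ we have $r\ge2(3r-g-1)$. By Lemma 7 and Proposition 9, the cokernel of $H_{2r}(X_g)\to H_{2r}(X_\infty)$ then has dimension at least $\sum_{h>g}b_0(3r-h)$. This cokernel is a subspace of $H_{2r}(X_\infty,X_g)$, so the two are equal.

Thus $H_d(X_\infty)\to H_d(X_\infty,X_g)$ is onto for $d\le\frac45g$. Also, for $r\le\frac25g$, the conditions of Lemma 7 cut out exactly the image of $H_{2r}(X_g)$. Dually:

(a) $H^k(X_g)$ is spanned by κ monomials for $k\le\frac45g-1$.

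(b) For $r\le\frac25g$, the relations of codimension $r$ on $X_g$ are spanned by the relations (1) with $N=1$, restricted to $\psi=0$.

**One marked point.** Consider the Gysin sequence
$$H^{k-1}(X_g)\to H^{k-2}(\mathcal M_{g,1})\xrightarrow{\ \psi\ }H^k(\mathcal M_{g,1})\to H^k(X_g).$$
By (a) and induction on $k$, the group $H^k(\mathcal M_{g,1})$ is spanned by monomials in $\psi$ and the $\kappa_i$ for $k\le\frac45g-1$. Moreover, for $r\le\frac25g$ we have $H^{2r-1}(X_g)=0$, so multiplication by $\psi$ into degree $2r$ is injective.

Let $\mathcal I_r\subset\mathbb C[\kappa,\psi]$ be the span of the relations (1) of codimension $r$ with $N=1$. Since $C_{j+3}=tC_j$, we have $\psi\mathcal I_{r-1}\subset\mathcal I_r$.

Let $f$ be a relation of codimension $r\le\frac25g$ on $\mathcal M_{g,1}$. By (b), $f\equiv\psi f'$ modulo $\mathcal I_r$ for some $f'$. By injectivity of $\psi$, the polynomial $f'$ is a relation. Induction on $r$ gives $f\in\mathcal I_r$.

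**No marked points.** Let $\pi:\mathcal M_{g,1}\to\mathcal M_g$ be the universal curve. Its κ classes are $\pi^*\kappa_i+\psi^i$, including for $i=0$. The operation $x\mapsto\pi_*(\psi x)$ is induced by the $\mathbb C[\kappa]$-linear map
$$\Pi:\mathbb C[\kappa][\psi]\to\mathbb C[\kappa],\qquad\psi^i\mapsto\kappa_i,$$
where $\kappa$ now denotes the classes of $\mathcal M_g$. Since $\pi_*(\psi\,\pi^*x)=(2g-2)x$, part 1 of the theorem follows.

Let $f$ be a relation of codimension $r\le\frac25g$ on $\mathcal M_g$. Then $\pi^*f\in\mathcal I_r$, so $f\in\Pi(\mathcal I_r)$. In the present variables, the generating series in (1) for $N=1$ is
$$e^{-\gamma}\,C_j(t\psi)/\Psi(t\psi),$$
where $\gamma$ is the series for $\mathcal M_g$. The map $\Pi$ sends it to
$$-\frac{\partial}{\partial p_j}e^{-\gamma}\quad(j\ge1),\qquad\qquad\Big(\kappa_0+\sum_ip_i\frac{\partial}{\partial p_i}\Big)e^{-\gamma}\quad(j=0).$$
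In both cases, a coefficient allowed by (1) is a multiple of a Faber–Zagier relation. So the Faber–Zagier relations span all relations of codimension $r$ in cohomology. They hold in the Chow ring [PP], so they span all relations there too.

Finally, Proposition 9 shows that the coefficients $[e^{-\gamma}]_{t^rp^\mu}$ with $|\mu|\le3r-g-1$ are linearly independent. The Faber–Zagier relations are those with $|\mu|\equiv3r-g-1\pmod2$. Their number is
$$\sum_{i\ge0}b_0(3r-g-1-2i)=\mathsf a(3r-g-1).\qquad∎$$
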